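\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\WF}{\operatorname{WF}}

\begin{document}

\title{Exact controllability without geometric conditions for the Schr\"odinger equation with power type nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the internal control problem for the Schr\"odinger equation with an odd power type nonlinearity on an arbitrary closed connected Riemannian manifold of dimension at least two. We prove that any two sufficiently small smooth states can be joined exactly, in any positive time, by a small smooth control supported in any nonempty open set. Neither the geometric control condition nor an observability inequality is assumed. The corresponding statement for the linear equation is false, for instance on the round sphere. The proof uses higher order linearization: three high frequency waves whose wave vectors cancel act as an additional control at the point where they cross. Poincar\'e recurrence spreads this control over the whole manifold, and an iterative algorithm makes it exact, with a cost of H\"older type.
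\end{abstract}

\section{Introduction}
\subsection{Background}

The internal control problem asks whether a wave can be driven from one state to another by a source acting in a small region. Its basic form for the Schr\"odinger equation is
\begin{equation}\label{eq_linear}
\left\{~
\begin{aligned}
&\rmi\partial_t u+\Delta u=f\quad\text{in }(0,T)\times M,\\
&u(0)=u_0,\qquad u(T)=u_1 .
\end{aligned}
\right.
\end{equation}
Here and below $(M,g)$ is a smooth compact connected Riemannian manifold without boundary, of dimension $n\ge2$. The control $f$ has to be supported in a given nonempty open set $\omega\subset M$. By \cite{Leb92}, see also \cite{DGL06}, problem \eqref{eq_linear} is solvable under the geometric control condition, which requires every geodesic to meet $\omega$. Every open set suffices on tori \cite{J90,AM14} and on negatively curved surfaces \cite{DJN22}. On the sphere, in contrast, a great circle that misses $\overline\omega$ prevents controllability even for smooth data. The survey \cite{Lau14} describes the characterization of the admissible regions $\omega$ as a widely open problem.

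For nonlinear equations, local exact controllability on tori is proved in \cite{RZ10}. Large data were controlled in large time in \cite{DGL06,Lau10} under the geometric control condition and a unique continuation hypothesis, and the latter hypothesis was removed in \cite{Loy25}. Quasilinear equations under the geometric control condition are treated in \cite{IN23}, and Lipschitz nonlinearities under a convexity condition in \cite{ZL26}. In all these works the linear equation is controllable from $\omega$. To our knowledge, it has remained open whether the nonlinear problem needs any hypothesis on $(M,\omega)$ at all.

In inverse problems, nonlinearity is known to give access to information that linear waves miss. This was discovered in \cite{KLU18}, where interacting waves serve as artificial point sources. The method was carried over to elliptic equations in \cite{FO20,LLLS21} and to Schr\"odinger evolutions in \cite{LOSST}. Our starting point is an observation of Lu, Salo and Xu \cite{LSX}. A nonlinearity of degree $m$ lets one multiply $m+1$ linear waves and choose their wave vectors separately on the characteristic set. The sum of these vectors then reaches frequencies at which the linear problem is exponentially unstable.

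We use this idea to remove all geometric hypotheses from the local control problem for
\begin{equation}\label{eq_main}
\left\{~
\begin{aligned}
&\rmi\partial_t u+\Delta u-c(x)|u|^{m-1}u=f\quad\text{in }(0,T)\times M,\\
&u(0)=u_0,\qquad u(T)=u_1 .
\end{aligned}
\right.
\end{equation}
The index $m=2p+1\ge3$ is an odd integer, and $c$ is a smooth real function without zeros. Both the focusing and the defocusing cubic equation are included.

\subsection{Linearization approach}\label{se1.2}

The first linearization of \eqref{eq_main} at zero is \eqref{eq_linear}, so we have to go to higher order. To see the mechanism, let $m=3$, $u_0=0$ and $f=\eps_1f_1+\eps_2f_2+\eps_3f_3$ with small complex parameters. Then $v_j=\partial_{\eps_j}u|_{\eps=0}$ solves the linear equation with source $f_j$, while $w=\partial_{\eps_1}\partial_{\eps_2}\partial_{\bar\eps_3}u|_{\eps=0}$ solves it with source $2cv_1v_2\bar v_3$. Testing against a solution $v_4$ of the homogeneous linear equation gives
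\begin{equation}\label{eq_identity}
\int_M w(T)\,\overline{v_4(T)}~\rmd V=-2\rmi\int_0^T\!\!\int_M c\,v_1v_2\bar v_3\bar v_4~\rmd V\rmd t .
\end{equation}
This is the counterpart of the Calder\'on type identity in \cite{LSX}. There the object to be detected is $c$. Here it is $v_4$, which may be exponentially small in $\omega$. We give $v_1,v_2,v_3$ a frequency higher than that of $v_4$, and we choose their space-time wave vectors $\zeta_j=(-|\xi_j|^2,\xi_j)$ according to
\begin{equation}\label{eq_rectangle}
\xi_1\perp\xi_2,\qquad \xi_3=\xi_1+\xi_2,\qquad\text{so that}\qquad \zeta_1+\zeta_2-\zeta_3=0 .
\end{equation}
The product $v_1v_2\bar v_3$ is then a low frequency source at the crossing point of the three waves, and this point need not lie in $\omega$.

Several ingredients have well known origins. The rectangles \eqref{eq_rectangle} are the resonances of the cubic equation, see \cite{CKSTT10}, and the creation of a zero mode by three waves appears in \cite{CDS10}. Higher order expansions were used in \cite{CC04} to recover finitely many uncontrollable directions. Enlarging the set of available forces step by step is the principle of \cite{AS05}. For Schr\"odinger equations it gives approximate controllability by forces taken from a saturating space \cite{S12,BDP26}. Our final iteration combines the time splitting of \cite{LR95} with tame estimates in the manner of Nash and Moser.

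The problem treated here is the following.
\begin{quote}
{\bf Join two small smooth states exactly by a solution of \eqref{eq_main}, when the manifold $M$, the region $\omega$ and the time $T$ are arbitrary.}
\end{quote}

The main result, Theorem \ref{thm_main}, solves this problem. It provides an exponent $\beta>0$ such that, for every large integer $s$ and every $T>0$, any two states that are small in $H^s(M)$ are joined by a control with
\begin{equation*}
\|f\|_{C^{\lfloor\beta s\rfloor}([0,T]\times M)}\le\big(\|u_0\|_{L^2}+\|u_1\|_{L^2}\big)^{\beta}.
\end{equation*}
Smooth states are joined by a smooth control. The result is local, and at finite regularity it loses derivatives. We also show that on the sphere it fails for $c=0$, and that the exponent of the cost cannot exceed $1/m$ there.

Three difficulties separate \eqref{eq_identity} from this result, and each occupies one section. On a curved manifold the three phases cannot in general be made to cancel on an open set. In Section \ref{se2} we prove that the interaction nevertheless produces any prescribed state concentrated at a point. Next, the three waves are much larger than their product, so they have to be created and removed very accurately, although their rays may never meet $\omega$. This is done in Section \ref{se3} by a finite hierarchy of interactions. Finally, the remaining errors have to be eliminated in finite time. Section \ref{se4} gives the algorithm for this, together with the example of the sphere.

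\section{Wave interaction with an arbitrary odd power type nonlinearity term}\label{se2}

We write
\begin{equation*}
N(u)=c|u|^{2p}u,\qquad Pu=\rmi\partial_tu+\Delta u-N(u),\qquad \|u\|_k=\|(1-\Delta)^{k/2}u\|_{L^2(M)} .
\end{equation*}
Since $H^n\subset L^\infty$, we have the tame estimate
\begin{equation}\label{eq_tame}
\|uv\|_k\le C_k\big(\|u\|_n\|v\|_k+\|u\|_k\|v\|_n\big).
\end{equation}
Consequently the Cauchy problem for $Pu=f$ is locally well posed in $H^n$, and higher regularity persists as long as $\|u\|_n$ stays bounded. Solutions of $Pu=0$ are called \emph{free}.

In Sections \ref{se2} and \ref{se3} the parameter $\eps$ runs through an arbitrary positive sequence tending to zero, of which finitely many terms may be discarded. Functions depend on $\eps$, whereas points, rays, exponents and neighbourhoods do not. For $a\in\mathbb R$ and $\rho>0$ we write
\begin{equation*}
b\in S^a_\rho\qquad\text{if}\qquad \|b\|_k=O(\eps^{a-k\rho})\quad\text{for all integers }k\ge0 .
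\end{equation*}
Thus $b$ has size $\eps^a$ and frequency at most about $\eps^{-\rho}$. By \eqref{eq_tame},
\begin{equation}\label{eq_product}
S^a_\rho\cdot S^{a'}_\rho\subset S^{a+a'-n\rho}_\rho .
\end{equation}
A function is \emph{negligible} on a set if it is $O(\eps^\infty)$ there with all space derivatives. It is \emph{concentrated at $x$} if it is negligible outside every neighbourhood of $x$. For functions that depend on time, all these bounds are uniform in time.

Fix $\sigma>0$ and put $h=\eps^\sigma$. In this section we use the time variable $\tau=t/h$, write $\mathcal U(\tau)=\rme^{\rmi h\tau\Delta}$, and identify vectors with covectors. A \emph{ray} is a curve $\gamma(\tau)=\exp_y(2\tau\xi)$, where $\xi=0$ is allowed. Its \emph{phase point} is $\hat\gamma(\tau)=(\gamma(\tau),\dot\gamma(\tau)/2)$, and its \emph{wave vector} is $(-|\xi|^2,\dot\gamma(\tau)/2)$. Rays, together with their wave vectors, are the null bicharacteristics of the symbol $\lambda+|\xi|^2$, where $\lambda$ is dual to $\tau$.

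We denote by $\WF$ the semiclassical wavefront set with parameter $h$, on $M$ or on $\mathbb R_\tau\times M$. An inclusion $\WF(u)\subset E$ always includes the assertion that $u$ is polynomially bounded in $1/h$ and has no wavefront set at fibre infinity. We use the following standard rules of the semiclassical calculus, see \cite{Al08,Z12} and \cite[Appendix E]{DZ19}.
\begin{description}
\item[(W1)] Fibrewise, $\WF(\bar u)=-\WF(u)$ and $\WF(uv)\subset\WF(u)+\WF(v)$. The wavefront set of a time slice $u(\tau)$ lies in the projection to $T^*M$ of the part of $\WF(u)$ at time $\tau$.
\item[(W2)] Let $v(\tau)=\mathcal U(\tau-\tau_*)b+\int_{\tau_*}^\tau\mathcal U(\tau-\tau')F(\tau')\,\rmd\tau'$. Then $\WF(v)$ lies in the union of $\WF(F)$, the null bicharacteristics that meet $\WF(F)$, and those whose phase point at time $\tau_*$ lies in $\WF(b)$ or in the projection of the part of $\WF(F)$ at time $\tau_*$.
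\item[(W3)] If $b\in S^a_\rho$ is concentrated at $x$ and $\rho<\sigma$, then $\WF(b)\subset\{(x,0)\}$. If $\WF(b)$ lies in a finite set and $\|b\|_0=O(\eps^a)$, then $b\in S^a_\sigma$.
\end{description}

A \emph{rectangle at $x$} is an element of the manifold
\begin{equation*}
\mathcal R_x=\{(\xi_1,\xi_2)\in(T_xM\setminus0)^2:\ \xi_1\perp\xi_2\}.
\end{equation*}
We put $\xi_0=0$ and $\xi_3=\xi_1+\xi_2$. The rays of the rectangle are $\gamma_j(\tau)=\exp_x(2\tau\xi_j)$, $0\le j\le3$, and $\zeta_j$ denotes their wave vectors at $\tau=0$. We first check that the nonlinearity creates no further rays.

\begin{lem}\label{lem_rays}
Let $a\ge2n\sigma$, let $I$ be a compact interval and let $\tau_*\in I$. Consider finitely many rays $\gamma_j$ that are at distinct points at time $\tau_*$. Assume that at most two of them meet at any point of $I\times M$, except possibly at one point $(0,x)$, where the rays that meet are the four rays of a rectangle. Let $b\in S^a_\sigma$ with $\WF(b)\subset\{\hat\gamma_j(\tau_*)\}_j$.

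Then the free solution with $u(\tau_*)=b$ exists on $I$, belongs to $S^a_\sigma$, and is negligible on compact subsets of $I\times M$ that the rays do not meet. If the rays are at distinct points at a time $\tau\in I$, then $\WF(u(\tau))\subset\{\hat\gamma_j(\tau)\}_j$.
\end{lem}

\begin{proof}
Consider the Picard iterates $u^{(0)}=\mathcal U(\tau-\tau_*)b$ and
\begin{equation*}
u^{(l+1)}(\tau)=u^{(0)}(\tau)-\rmi h\int_{\tau_*}^\tau\mathcal U(\tau-\tau')N(u^{(l)}(\tau'))~\rmd\tau' .
\end{equation*}
Since $\|b\|_n\to0$, the solution exists on $I$, and \eqref{eq_tame} shows that $u$ and all $u^{(l)}$ lie in $S^a_\sigma$. By \eqref{eq_product} and induction, $u-u^{(l)}\in S_\sigma^{a+l(m-1)(a-n\sigma)}$. The exponent tends to infinity, so it suffices to prove the remaining assertions for each iterate. The hypotheses persist on a slightly larger open interval, on which we work.

Let $E$ be the set whose fibre over $(\tau,y)$ consists of all integer combinations, with coefficients adding up to $1$, of the wave vectors of the rays through $(\tau,y)$. The term $N(v)$ has $p+1$ factors $v$ and $p$ factors $\bar v$. Hence (W1) shows that $\WF(v)\subset E$ implies $\WF(N(v))\subset E$.

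Where two rays with momenta $\xi\ne\xi'$ meet, the value of the symbol on the combination with coefficients $k$ and $1-k$ is $k(k-1)|\xi-\xi'|^2$. Over $(0,x)$ the fibre is $\mathbb Z\zeta_1+\mathbb Z\zeta_2$, and the value of the symbol at $k\zeta_1+k'\zeta_2$ is
\begin{equation}\label{eq_symbol}
k(k-1)|\xi_1|^2+k'(k'-1)|\xi_2|^2 .
\end{equation}
These values vanish only for $k,k'\in\{0,1\}$. Thus the characteristic points of $E$ are exactly the wave vectors of the given rays. At time $\tau_*$ the set $E$ has no other points. By (W2) and induction, $\WF(u^{(l)})\subset E$ for all $l$. The assertions follow from this and (W1).
\end{proof}

Now fix a rectangle at $x$, and fix $\tau_0>0$ so small that its four rays are at distinct points for $0<|\tau|\le\tau_0$. The next result is the form of \eqref{eq_identity} that we need.

\begin{thm}\label{thm_onto}
Let $G$ be a polynomial in two variables with $G(1,1)\ne0$. Assume that $\|b\|_0=O(1)$ and $\WF(b)\subset\{(x,0)\}$. Then there are $q_1,q_2,q_3$ with
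\begin{equation*}
\WF(q_j)\subset\{(x,\xi_j)\},\qquad \|q_1\|_0=O(h^{-1/2}),\qquad \|q_2\|_0+\|q_3\|_0=O(1),
\end{equation*}
such that the waves $v_j=\mathcal U(\tau)q_j$ satisfy
\begin{equation}\label{eq_onto}
\int_{-\tau_0}^{\tau_0}\mathcal U(-\tau)\Big(c\,v_1v_2\bar v_3\,G(|v_2|^2,|v_3|^2)\Big)~\rmd\tau=b+O(h^\infty).
\end{equation}
\end{thm}

\begin{proof}
{\bf Step 1: choice of the waves.}
Use normal coordinates $y$ at $x$. Let $\chi$ be a real cutoff, supported in a small coordinate ball and equal to $1$ near $0$. For $0<r\le1$ and $\eta\in\mathbb R^n$ put
\begin{equation*}
\left\{~
\begin{aligned}
q_2^r&=\chi(y/r)\,\rme^{\rmi(y\cdot\xi_2+|y|^2/2)/h},\\
q_3^r&=\chi(y/r)\,\rme^{\rmi(y\cdot\xi_3-|y|^2/2)/h},\\
e_\eta&=\chi(y)\,\rme^{\rmi y\cdot\eta/h}.
\end{aligned}
\right.
\end{equation*}
Let $v_j^r=\mathcal U(\tau)q_j^r$ and $V_r=c\,v_2^r\,\overline{v_3^r}\,G(|v_2^r|^2,|v_3^r|^2)$. For the moment $r$ is fixed.

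On a short time interval independent of $r$, and for bounded $\eta$, the WKB construction represents $v_2^r$, $v_3^r$ and $\mathcal U(\tau)e_\eta$, modulo $O(h^\infty)$, as classical amplitudes times $\rme^{\rmi\varphi/h}$. The real phases $\varphi_2,\varphi_3,\varphi_\eta$ solve $\partial_\tau\varphi+|\rmd_y\varphi|_g^2=0$ and do not depend on $r$. The leading amplitudes equal $1$ at $(\tau,y)=0$. All coefficients of the amplitudes solve transport equations. Hence they agree with those for $r=1$ in a neighbourhood of the origin that depends only on $r$.

Since $g^{jk}=\delta^{jk}+O(|y|^2)$, the phase with initial value $y\cdot\xi+\iota|y|^2/2$, $\iota\in\{0,\pm1\}$, is
\begin{equation*}
y\cdot\xi-\tau|\xi|^2+\tfrac{\iota}{2}|y-2\tau\xi|^2+O(|(\tau,y)|^3).
\end{equation*}
By \eqref{eq_rectangle}, the total phase $\Phi=\varphi_\eta+\varphi_2-\varphi_3-\varphi_{\eta'}$ is therefore
\begin{equation}\label{eq_phase}
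\begin{aligned}
\Phi={}&y\cdot(\eta-\eta'-\xi_1)-\tau\big(|\eta|^2-|\eta'|^2-|\xi_1|^2\big)\\
&+\tfrac12|y-2\tau\xi_2|^2+\tfrac12|y-2\tau\xi_3|^2+O(|(\tau,y)|^3).
\end{aligned}
\end{equation}

{\bf Step 2: stationary phase.}
For $(\eta',\eta)=(0,\xi_1)$ the origin is a critical point of $\Phi$ in $(\tau,y)$. Its Hessian $H$ is positive definite because $\xi_2\ne\xi_3$. Let $\psi(\tau,y)$ be a cutoff with sufficiently small support, equal to $1$ near the origin. For $(\eta',\eta)$ in a neighbourhood $O'\times O$ of $(0,\xi_1)$, the phase has exactly one critical point in the support of $\psi$, with critical value $\Sigma(\eta',\eta)$. Neither $\psi$ nor $O'\times O$ depends on $r$. Stationary phase gives
\begin{equation}\label{eq_kernel}
\iint\psi V_r\,\mathcal U(\tau)e_\eta\,\overline{\mathcal U(\tau)e_{\eta'}}~\rmd V\rmd\tau
=h^{\frac{n+1}2}\rme^{\rmi\Sigma(\eta',\eta)/h}\mathfrak a_r(\eta',\eta;h)+O(h^\infty).
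\end{equation}
The symbol $\mathfrak a_r$ is elliptic at $(0,\xi_1)$, since $c(x)G(1,1)\ne0$. By Step 1, $\mathfrak a_r-\mathfrak a_1=O(h^\infty)$ in a neighbourhood of $(0,\xi_1)$ that depends on $r$.

By \eqref{eq_phase}, $\rmd\Sigma=0$ at $(0,\xi_1)$. We claim that the mixed Hessian $\Sigma_{\eta'\eta}$ is invertible there. Vary $\eta$ in a direction $\dot\eta$, and let $(\dot\tau,\dot y)$ be the variation of the critical point. Then \eqref{eq_phase} gives
\begin{equation*}
H(\dot\tau,\dot y)=(2\xi_1\cdot\dot\eta,\,-\dot\eta),\qquad \Sigma_{\eta'\eta}\dot\eta=-\dot y .
\end{equation*}
Suppose that $\dot y=0$. Taking the scalar product of the first equation with $(1,2\xi_1)$, we obtain
\begin{equation*}
0=\dot\tau\big(4\xi_2\cdot(\xi_2-\xi_1)+4\xi_3\cdot(\xi_3-\xi_1)\big)=8|\xi_2|^2\dot\tau .
\end{equation*}
Thus $\dot\tau=0$, and then $\dot\eta=0$. This proves the claim.

{\bf Step 3: inversion.}
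For $F$ supported in $O$, define
\begin{equation*}
q_1=h^{-n/2}\int e_\eta F(\eta)~\rmd\eta,\qquad
\mathcal T_r=\int\mathcal U(-\tau)\big(\psi V_r\,\mathcal U(\tau)q_1\big)~\rmd\tau .
\end{equation*}
Let $\mathcal F[b](\eta')=h^{-n/2}\int b\,\overline{e_{\eta'}}\,\rmd V$. Up to a constant, this is the semiclassical Fourier transform of $\chi\sqrt{\det g}\,b$. Hence it is bounded in $L^2$, and its wavefront set lies in $\{(0,0)\}$. By \eqref{eq_kernel}, on $O'$ we have
\begin{equation*}
\mathcal F[\mathcal T_r]=h^{1/2}\mathcal K_rF+O(h^\infty)\|F\|_{L^2},\qquad
\mathcal K_rF=h^{-n/2}\int\rme^{\rmi\Sigma/h}\mathfrak a_rF~\rmd\eta .
\end{equation*}
After shrinking $O'\times O$, Step 2 shows that $\mathcal K_r$ is a semiclassical Fourier integral operator of order zero associated with the canonical transformation $(\eta,-\Sigma_\eta)\mapsto(\eta',\Sigma_{\eta'})$. This transformation maps $(\xi_1,0)$ to $(0,0)$, and $\mathcal K_1$ is elliptic there. Such an operator has a microlocal inverse which is bounded on $L^2$ and is associated with the inverse transformation \cite[Chapters 10--11]{Z12}. We thus find $F$, supported in $O$, with
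\begin{equation*}
\|F\|_{L^2}=O(h^{-1/2}),\qquad \WF(F)\subset\{(\xi_1,0)\},\qquad h^{1/2}\mathcal K_1F=\mathcal F[b]+O(h^\infty)\ \text{ on }O'.
\end{equation*}
The corresponding $q_1$ has the required properties. Since $\mathfrak a_r-\mathfrak a_1$ is negligible near $(0,\xi_1)$, the function $(\mathcal K_r-\mathcal K_1)F$ has empty wavefront set. Therefore, for each fixed $r$,
\begin{equation}\label{eq_fixedr}
\|\mathcal F[\mathcal T_r-b]\|_{L^2(O')}=O(h^\infty).
\end{equation}

{\bf Step 4: shrinking the supports.}
Choose a decreasing sequence $h_l\le l^{-2}$ such that, for $r=1/l$ and $h\le h_l$, the norm in \eqref{eq_fixedr} is at most $h^l$. Put $r(h)=1/l$ for $h_{l+1}<h\le h_l$. Then $h^{1/2}\le r(h)\to0$, and \eqref{eq_fixedr} holds with $r=r(h)$.

Let $q_j=q_j^{r(h)}$ for $j=2,3$. The supports of these functions shrink to $x$. In their Fourier transforms, away from $\xi_j$, each integration by parts gains a factor $h/r\le h^{1/2}$. Hence $\WF(q_j)\subset\{(x,\xi_j)\}$. By (W1), (W2) and \eqref{eq_rectangle}, the wavefront set of $V_{r(h)}v_1$ contains at most the zero covector over $(0,x)$. So the cutoff $\psi$ may be dropped at the cost of a negligible error, and $\WF(\mathcal T_{r(h)}-b)\subset\{(x,0)\}$. This last point is excluded by \eqref{eq_fixedr}, which proves \eqref{eq_onto}.
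\end{proof}

We next insert these waves into the nonlinear equation. From now on $\theta_0=1/(4mn)$.

\begin{thm}\label{thm_collision}
Let $a=(m+1)\alpha$ and $0<\sigma\le\theta_0\alpha$. Assume that $b\in S^a_\sigma$ and $\WF(b)\subset\{(x,0)\}$. Then there is a free solution $u\in S^\alpha_\sigma$ on $|\tau|\le\tau_0$, negligible away from the four rays, such that
\begin{equation*}
u(-\tau_0)=b+d^-,\qquad u(\tau_0)=b'+d^+ .
\end{equation*}
Here $d^\pm\in S^\alpha_\sigma$ with $\WF(d^\pm)\subset\{\hat\gamma_j(\pm\tau_0):j=1,2,3\}$, and
\begin{equation*}
b'\in S_\sigma^{a+\alpha/2},\qquad \WF(b')\subset\{(x,0)\}.
\end{equation*}
\end{thm}

\begin{proof}
For a monomial in variables $w_j,\bar w_j$, let $k_j$ be the number of factors $w_j$ minus the number of factors $\bar w_j$. Expand $|w_1+w_2+w_3|^{2p}(w_1+w_2+w_3)$. The monomials with $(k_1,k_2,k_3)=(1,1,-1)$ and exactly one factor from $\{w_1,\bar w_1\}$ add up to
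\begin{equation}\label{eq_resonant}
w_1w_2\bar w_3\,G(|w_2|^2,|w_3|^2),
\end{equation}
where $G$ is homogeneous of degree $p-1$ and has positive coefficients.

Put $w_0=\mathcal U(\tau+\tau_0)b$. Apply Theorem \ref{thm_onto} to this $G$ and to $\eps^{-a}w_0(0)$, and set
\begin{equation*}
w_1=(\rmi h)^{-1}\eps^{2\alpha}v_1\in S_\sigma^{2\alpha-2\sigma},\qquad
w_2=\eps^\alpha v_2\in S^\alpha_\sigma,\qquad w_3=\eps^\alpha v_3\in S^\alpha_\sigma .
\end{equation*}
Let $W=w_0+w_1+w_2+w_3$, and let $u$ be the free solution with $u(-\tau_0)=W(-\tau_0)$. Let $b'$ be $u(\tau_0)$ multiplied by a cutoff that equals $1$ near $x$ and vanishes near $\gamma_j(\tau_0)$, $j=1,2,3$. Lemma \ref{lem_rays} gives all assertions except the size of $b'$.

By \eqref{eq_product} we have $u-W\in S_\sigma^{m\alpha-(m-1)n\sigma}$, and hence
\begin{equation*}
N(u)-N(W)\in S_\sigma^{(2m-1)\alpha-2(m-1)n\sigma}.
\end{equation*}
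A monomial of $N(W)$ that contains a factor from $\{w_0,\bar w_0\}$, or at least two factors from $\{w_1,\bar w_1\}$, belongs to $S_\sigma^{(m+2)\alpha-4\sigma-(m-1)n\sigma}$. Since $m\ge3$ and $2mn\sigma\le\alpha/2$, both classes are contained in $S_\sigma^{a+\alpha/2}$.

Consider one of the remaining monomials. If it involves only one wave $w_j$, its wavefront set lies on the bicharacteristic of $\gamma_j$. Otherwise its wavefront set contains at most the covector $(k_1+k_3)\zeta_1+(k_2+k_3)\zeta_2$ over $(0,x)$. As $k_1+k_2+k_3=1$, this covector vanishes only for $(k_1,k_2,k_3)=(1,1,-1)$. By (W2) and \eqref{eq_symbol}, the contribution of the monomial to Duhamel's formula at time $\tau_0$ is thus negligible on the support of the cutoff, unless the monomial occurs in \eqref{eq_resonant}. Modulo $S_\sigma^{a+\alpha/2}$, therefore, $b'$ equals the cutoff times
\begin{equation*}
\mathcal U(\tau_0)\Big(w_0(0)-\eps^a\int_{-\tau_0}^{\tau_0}\mathcal U(-\tau)\big(c\,v_1v_2\bar v_3\,G(|v_2|^2,|v_3|^2)\big)~\rmd\tau\Big).
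\end{equation*}
This expression is negligible by \eqref{eq_onto}.
\end{proof}

\begin{rem}
The waves in \cite{LSX} are exact plane waves, and the resulting transform is the Fourier transform. In our setting \eqref{eq_rectangle} is imposed at a single point. The quadratic terms in the phases of $q_2$ and $q_3$ make this point a nondegenerate critical point whatever the curvature is. The price is the factor $h^{-1/2}$.
\end{rem}

\section{Removal of concentrated states with an arbitrary control region}\label{se3}

We return to the time variable $t$. Our aim is to drive a state concentrated at any point of $M$ to zero, up to an arbitrarily high power of $\eps$ and with an arbitrarily small increase of its frequency exponent.

Let an exponent $\rho'>0$ be given. A \emph{path from $b$ to $b'$} of size $\mu$, accuracy $A$ and duration $t_1$ is a pair $(U,f)$ of functions on $[0,t_1]\times M$ with the following properties.
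\begin{description}
\item[(P1)] $U\in S^\mu_{\rho'}$, and $U$ is smooth apart from a bounded number of jumps in time.
\item[(P2)] $f\in C_c^\infty((0,t_1)\times\omega)$, and $\partial_t^jf\in S_{\rho'}^{\mu-2j\rho'}$ for all $j\ge0$.
\item[(P3)] The function $PU-f$ between the jumps, the jumps themselves, and the differences $U(0)-b$ and $U(t_1)-b'$ belong to $S^A_{\rho'}$.
\end{description}
The path \emph{avoids} a finite set $Z\subset M$ if $U$ is negligible in a neighbourhood of $Z$.

Paths can be concatenated, and a path that ends at $0$ can be prolonged by zero. Since $c$ is real, complex conjugation combined with $t\mapsto t_1-t$ turns a path from $b$ to $b'$ into one from $\overline{b'}$ to $\bar b$. Finally, suppose that $(U,f)$ avoids $Z$, and that $u\in S^\mu_{\rho'}$ is a free solution which is negligible outside every neighbourhood of $Z$. Then $N(U+u)-N(U)-N(u)$ is negligible, so $(U+u,f)$ is again a path. We call this \emph{superposition}.

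\begin{defn}
Let $0<\theta\le\theta_0$, and let $Z\subset M\setminus\{x\}$ be finite. The point $x$ is $\theta$-removable avoiding $Z$ if the following holds for every sequence $\eps\to0$. Whenever
\begin{equation*}
0<\rho<\rho'\le\theta a,\qquad A>0,
\end{equation*}
and $b\in S^a_\rho$ is concentrated at $x$, there is a path from $b$ to $0$ of size $\theta a$, accuracy $A$ and duration $\eps^\rho$ that avoids $Z$.
\end{defn}

This property is preserved when $\theta$ or $Z$ is made smaller.

\begin{lem}\label{lem_base}
Every $x\in\omega$ is $\theta_0$-removable avoiding any finite subset of $M\setminus\{x\}$.
\end{lem}

\begin{proof}
Take $\sigma=\rho'$ and $h=\eps^\sigma$. By (W3) and Lemma \ref{lem_rays}, the free solution with $u(0)=b$ is concentrated at $x$ for $0\le t\le h$. The equation gives $\partial_t^ju\in S_\sigma^{a-2j\sigma}$. Let $U=\psi(t/h)u$, where $\psi$ is real and smooth, equals $1$ near $0$, and vanishes on $[1/2,\infty)$. Then
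\begin{equation*}
PU=\rmi h^{-1}\psi'u+(\psi-\psi^m)N(u)
\end{equation*}
has compact support in $0<t<h$. Put $f=\chi PU$, where $\chi\in C_c^\infty(\omega)$ equals $1$ near $x$. Then $PU-f$ is negligible and $\partial_t^jf\in S_\sigma^{a-\sigma-2j\sigma}$. Since $a-\sigma\ge\theta_0a$ and $h\le\eps^\rho$, this gives the required path.
\end{proof}

The next result is the inductive step. It says that the three auxiliary waves may begin and end at removable points instead of points of $\omega$.

\begin{thm}\label{thm_step}
Let $0<\theta\le\theta_0$, and let $Z\subset M\setminus\{x\}$ be finite. Suppose that there are a rectangle at $x$ and six distinct times $\tau_j^-<0<\tau_j^+$, $j=1,2,3$, such that the following holds with $I_j=[\tau_j^-,\tau_j^+]\setminus\{0\}$.
\begin{description}
\item[(G1)] $\gamma_1(\tau)\ne\gamma_2(\tau)$ for $\tau\in I_1\cap I_2$.
\item[(G2)] $\gamma_j(\tau)\notin Z\cup\{x\}$ for $\tau\in I_j$.
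\item[(G3)] For $\tau=\tau_j^\pm$ the points $\gamma_1(\tau),\gamma_2(\tau),\gamma_3(\tau)$ are distinct, and $\gamma_j(\tau)$ is $\theta$-removable avoiding the set formed by $Z$, $x$ and the other two points.
\end{description}
Then $x$ is $\frac{\theta}{m+1}$-removable avoiding $Z$.
\end{thm}

\begin{proof}
Let $a=(m+1)\alpha$ and $0<\rho<\rho'\le\theta\alpha$, and let $b\in S^a_\rho$ be concentrated at $x$. All paths below have size $\theta\alpha$ and the prescribed accuracy $A$. Choose $\rho<\sigma<\sigma'<\rho'$ and put $h=\eps^\sigma$. Take $\tau_0<\min|\tau_j^\pm|$ as in Section \ref{se2}, and take $L>\max|\tau_j^\pm|$.

{\bf Step 1: removing and creating the auxiliary waves.}
Let $d^+\in S^\alpha_\sigma$ with $\WF(d^+)\subset\{\hat\gamma_j(\tau_0):j=1,2,3\}$. We construct a path from $d^+$ to $0$ of duration $Lh$ that avoids $Z\cup\{x\}$.

Follow the free solution from $\tau=\tau_0$ to the smallest of the three times $\tau_j^+$. By (G1), Lemma \ref{lem_rays} applies, and by (G2) the solution is negligible near $Z\cup\{x\}$. At time $\tau_j^+$ a partition of unity splits it into three pieces in $S_\sigma^\alpha\subset S^\alpha_{\sigma'}$. The wavefront set of each piece contains at most the phase point of its ray.

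Apply (G3) to the $j$th piece, with the exponents $(\alpha,\sigma',\rho')$ in place of $(a,\rho,\rho')$. This gives a path to $0$ of duration $\eps^{\sigma'}=o(h)$. During such a short time, the free solution that starts from the sum of the other two pieces is negligible outside every neighbourhood of their two positions. So the two may be superposed, after which only this free solution is left. We follow it to the next of the times $\tau_i^+$ and repeat the argument, and then do so once more. This gives the required path.

Now let $d^-\in S^\alpha_\sigma$ with $\WF(d^-)\subset\{\hat\gamma_j(-\tau_0):j=1,2,3\}$. Apply the same construction to $\overline{d^-}$ and the rays $\gamma_j(-\tau)$, and reverse time. We obtain a path from $0$ to $d^-$ of duration $Lh$ that avoids $Z\cup\{x\}$.

{\bf Step 2: one round.}
By (W3) and Lemma \ref{lem_rays}, the free solution that starts from $b$ is concentrated at $x$ for $0\le t\le Lh$. Its final value $\tilde b\in S^a_\sigma$ has wavefront set in $\{(x,0)\}$. Apply Theorem \ref{thm_collision} to $\tilde b$, obtaining $d^\pm$ and $b'$.

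Superposing the creation of $d^-$ with this free solution leads from $b$ to $\tilde b+d^-$. The solution of Theorem \ref{thm_collision}, which avoids $Z$ by (G2), leads on to $b'+d^+$. We then superpose the removal of $d^+$ with the free solution that starts from $b'$, which again stays concentrated at $x$. Altogether we have a path of duration $O(\eps^\sigma)$ that avoids $Z$ and leads from $b$ to a state concentrated at $x$ in the class
\begin{equation*}
S_\sigma^{a_1},\qquad a_1=\Big(1+\frac1{2m+2}\Big)a .
\end{equation*}

{\bf Step 3: repetition.}
The new state satisfies the original hypotheses with $(a_1,\sigma)$ in place of $(a,\rho)$. We may therefore repeat Steps 1 and 2, with exponents $\sigma<\sigma_2<\sigma_3<\dots<\rho'$. The size exponents of the paths only increase. After a number of rounds independent of $\eps$, the state lies in $S^A_{\rho'}$ and may be replaced by $0$ according to (P3). The total duration is $O(\eps^\sigma)=o(\eps^\rho)$.
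\end{proof}

To verify (G1)--(G3) we need a few facts about geodesics. In what follows, geodesics have unit speed and are defined on all of $\mathbb R$, and $\ell_v$ is the geodesic with initial velocity $v\in SM$. We repeatedly use an elementary alternative. If $\ell_v(t)=\ell_{v'}(t')$, then either the two velocities are parallel and the geodesics agree up to reparametrization, or $(t,t')$ is an isolated solution of this equation.

Some points cannot be avoided by varying a direction, as antipodal points on the sphere show. We therefore introduce
\begin{equation*}
\mathcal C(y)=\big\{z\in M:\ \{v\in S_yM: z\in\ell_v(\mathbb R)\}\text{ has positive measure}\big\}.
\end{equation*}
Note that $y\in\mathcal C(y)$, and that the relation $z\in\mathcal C(y)$ is Borel. We call $v\in S_yM$ \emph{regular} if it is recurrent for the geodesic flow as $t\to-\infty$, and if $\ell_v$ passes through $y$ only with velocity $v$.

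\begin{lem}\label{lem_geo}
{\rm a)} Each set $\mathcal C(y)$ is countable.
{\rm b)} For each $z$, we have $z\notin\mathcal C(y)$ for almost every $y$.
{\rm c)} Almost every $v\in SM$ is regular.
\end{lem}

\begin{proof}
a) Otherwise there are an integer $R$ and infinitely many distinct points $z_i$ such that the sets $E_i=\{v\in S_yM:z_i\in\ell_v([-R,R])\}$ have measure at least $1/R$. The pairs $(v,v')$ that lie in infinitely many $E_i\times E_i$ then form a set of positive measure. For such a pair, two compact geodesic segments have infinitely many common points, so $\ell_{v'}$ is a reparametrization of $\ell_v$. For each $v$ this leaves only countably many $v'\in S_yM$. As $n\ge2$, we have a contradiction.

b) The vectors whose geodesic passes through $z$ form the image of $S_zM\times\mathbb R$ under the geodesic flow. This is a null set in $SM$ because $n<2n-1$. Now apply Fubini's theorem.

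c) Almost every vector is recurrent by Poincar\'e's theorem. A geodesic cannot return to a point with the opposite velocity, since it would then be symmetric about the middle time and have velocity zero there. By the alternative above, each geodesic has only countably many times at which it is at a point that it also visits with another velocity. The claim follows from Fubini's theorem and the invariance of the Liouville measure.
\end{proof}

\begin{thm}\label{thm_all}
There is $\theta\in(0,\theta_0]$, depending only on $(M,g)$, $\omega$ and $m$, such that every point of $M$ is $\theta$-removable, with $Z=\emptyset$.
\end{thm}

\begin{proof}
Call an open set $\Omega$ \emph{$\theta$-good} if almost every $y\in\Omega$ is $\theta$-removable avoiding each finite set disjoint from $\mathcal C(y)$, for all coefficients $c$ as in \eqref{eq_main}. Call it \emph{good} if this holds for some $\theta$. Finite unions of good sets are good, and $\omega$ is good by Lemma \ref{lem_base}.

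{\bf Step 1: condition (G3) is generic.}
Let $\Omega$ be $\theta$-good, let $x\in M$, and let $Z$ be finite. We claim that the following holds for almost every rectangle at $x$ and almost every $\tau$. The points $\gamma_1(\tau),\gamma_2(\tau),\gamma_3(\tau)$ are distinct, and each of them that lies in $\Omega$ is $\theta$-removable avoiding $Z$, $x$ and the other two.

By Fubini's theorem we may fix $\tau\ne0$ and $j\in\{1,2,3\}$. The map $\mathcal R_x\to T_xM\setminus0$ given by $\xi_j$ is a submersion, because it commutes with rotations and dilations. The critical points of $\exp_x$ form a null set, because conjugate points are isolated along each geodesic. Hence $y=\gamma_j(\tau)$ lies outside any given null set for almost every rectangle. We may thus assume that $y$ is not one of the exceptional points of $\Omega$ and, by Lemma \ref{lem_geo} b), that $\mathcal C(y)$ does not meet $Z\cup\{x\}$.

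It remains to show that $\gamma_i(\tau)\notin\mathcal C(y)$ almost everywhere, for $i\in\{1,2,3\}\setminus\{j\}$. Restrict to a fibre on which $\xi_j$, and hence $y$, is fixed. On this fibre $|\xi_i|$ has no critical point. For $j=1,2$ one sees this by changing the length of the other side of the rectangle. For $j=3$ the vector $\xi_i$ runs over the sphere with diameter $[0,\xi_3]$, without its two poles, and $|\xi_i|^2=\xi_i\cdot\xi_3$ is the height function. By the Gauss lemma, the differential of $\exp_x(2\tau\xi_i)$ along the fibre is nowhere zero. So the preimage of each point is a null subset of the fibre. Lemma \ref{lem_geo} a) and Fubini's theorem prove the claim.

{\bf Step 2: $M$ is good.}
Let $\Omega_*$ be the union of all good sets. By compactness it suffices to show that $\Omega_*=M$. If this is false, then, as $M$ is connected, some small open geodesic ball in $\Omega_*$ has a boundary point $x_*\notin\Omega_*$. Since $n\ge2$, there is a rectangle at $x_*$ for which $\xi_1$ and $\xi_2$, and hence $\xi_3$, point strictly into this ball. After scaling the rectangle, the three points $\exp_{x_*}\xi_j$ lie in $\Omega_*$, and so in a single $\theta$-good set $\Omega$. For all $x$ in a neighbourhood $\Omega'$ of $x_*$, the set
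\begin{equation*}
\mathcal O_x=\{(\xi_1,\xi_2)\in\mathcal R_x:\ \exp_x\xi_j\in\Omega,\ j=1,2,3\}
\end{equation*}
is open and nonempty.

By Lemma \ref{lem_geo} c), for almost every $x\in\Omega'$ almost every direction at $x$ is regular. Fix such an $x$, and a finite set $Z$ disjoint from $\mathcal C(x)$. For almost every rectangle in $\mathcal O_x$, the three directions $\xi_j/|\xi_j|$ are regular, their geodesics miss $Z$, and the conclusion of Step 1 holds.

By regularity, the geodesics in the directions $\xi_1$ and $\xi_2$ are not reparametrizations of each other. They therefore meet for only countably many pairs of parameters. Excluding countably many ratios $|\xi_1|/|\xi_2|$ for each pair of directions, we ensure that $\gamma_1(\tau)\ne\gamma_2(\tau)$ for all $\tau\ne0$. Fix a rectangle with all these properties.

Each of $\gamma_1,\gamma_2,\gamma_3$ meets $\Omega$ at a positive time and, by recurrence, also at a negative time. If it returns to $x$, then it is periodic by regularity, and so it meets $\Omega$ before the first return in either direction. In all cases there are open intervals of positive and of negative times at which $\gamma_j$ lies in $\Omega$ and up to which (G2) holds. By Step 1 we can choose six distinct times in these intervals that satisfy (G3). Theorem \ref{thm_step} now shows that $\Omega'$ is $\frac\theta{m+1}$-good. This contradicts $x_*\notin\Omega_*$.

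{\bf Step 3: all points.}
Let $M$ be $\theta$-good, and let $x$ be arbitrary. Use Step 1 with $\Omega=M$ and $Z=\emptyset$. Choose the six times so small that the rays stay within the injectivity radius of $x$. Then (G1)--(G3) hold, and $x$ is $\frac\theta{m+1}$-removable.
\end{proof}

\section{Control algorithm and an example}\label{se4}

Fix a nonempty open set $\omega'$ whose closure lies in $\omega$. Let $\theta$ be given by Theorem \ref{thm_all} for the region $\omega'$, and put
\begin{equation*}
\beta=\theta/16,\qquad k_s=\lfloor\beta s\rfloor .
\end{equation*}

\subsection{One step of the algorithm}\label{se4.1}

We remove a localized low frequency piece of a general state and treat the rest as a perturbation. This lowers the $L^2$ norm by a fixed factor and hardly increases the high norms.

\begin{lem}\label{lem_onestep}
For each integer $s\ge n/\beta$ there are $\eps_s,\kappa_s\in(0,1)$ with the following property. Let $\|e\|_s\le1$ and $0<\eps:=\|e\|_0\le\eps_s$. Then there are $t_1\le\eps^{1/s}$ and $f\in C_c^\infty((0,t_1)\times\omega')$ such that the solution of $Pu=f$, $u(0)=e$ exists on $[0,t_1]$ and satisfies
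\begin{equation}\label{eq_low}
\|f\|_{C^{k_s}}\le\eps^{\theta/2},\qquad \sup_t\|u(t)\|_n\le2\eps^{\theta/2},\qquad \|u(t_1)\|_0\le\kappa_s\eps .
\end{equation}
Moreover, for $l=s$, and also for $l=s+2$ if $e\in H^{s+2}$,
\begin{equation}\label{eq_high}
1+\|u(t_1)\|_l\le\big(1+\eps^{\frac1{2s}}\big)\big(1+\|e\|_l\big).
\end{equation}
\end{lem}

\begin{proof}
Put
\begin{equation*}
\rho_0=\frac{1+\theta/16}{s},\qquad \rho=\frac{1+\theta/8}{s},\qquad \rho'=\frac{1+\theta/4}{s+2},\qquad t_1=\eps^\rho .
\end{equation*}
Since $\theta s\ge16n\ge32$ and $k_s\ge n$, we have
\begin{equation}\label{eq_exponents}
\rho_0<\rho<\rho'\le2/s\le\theta,\qquad (2k_s+n)\rho'\le3\theta/8 .
\end{equation}

{\bf Step 1: a uniform form of Theorem \ref{thm_all}.}
We claim that for each $x\in M$ there is an integer $\nu$ with the following property. Suppose that
\begin{equation}\label{eq_piece}
\eps\le1/\nu,\qquad b\in C_c^\infty(B(x,1/\nu)),\qquad \|b\|_k\le\eps^{1-k\rho}\quad(0\le k\le\nu).
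\end{equation}
Then there are a piecewise smooth $U$ on $[0,t_1]\times M$ and $f\in C_c^\infty((0,t_1)\times\omega')$ such that
\begin{equation}\label{eq_uniform}
\|f\|_{C^{k_s}}\le\eps^{\theta/2},\qquad \sup_t\|U\|_n\le\eps^{\theta/2},\qquad \sup_t\|U\|_{s+2}\le\eps^{\theta/2-1},
\end{equation}
and such that the $H^{s+2}$ norms of the errors listed in (P3), with $b'=0$, add up to at most $\eps^2$. For $PU-f$ we mean the supremum in time.

If the claim is false, we obtain a counterexample $(\eps_\nu,b_\nu)$ for every $\nu$. This sequence belongs to $S^1_\rho$ and is concentrated at $x$. Theorem \ref{thm_all} gives a path to $0$ of size $\theta$ and accuracy $4$. By \eqref{eq_exponents}, the three quantities in \eqref{eq_uniform} are then $O(\eps^{5\theta/8})$, $O(\eps^{5\theta/8})$ and $O(\eps^{3\theta/4-1})$, and the errors are $O(\eps^{3-\theta/4})$. For large $\nu$ this is a contradiction.

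Cover $M$ by finitely many of the balls $B(x,1/\nu)$. Choose smooth real functions $\chi_1,\dots,\chi_J$, each compactly supported in one of these balls, with $\sum\chi_j^2=1$. From now on constants may depend on $s$ and on these choices, and $\eps$ is sufficiently small.

{\bf Step 2: the piece to be removed.}
Among the $\chi_j$ choose $\chi$ with $\|\chi e\|_0^2\ge\eps^2/J$. Let $\Pi$ be the spectral projection of $(1-\Delta)^{1/2}$ on $[0,\eps^{-\rho_0}]$, and put
\begin{equation}\label{eq_b}
b=Qe,\qquad Q=\chi\Pi\chi .
\end{equation}
Then $\|b\|_0\le\eps$ and $\|b\|_k\le C_k\eps^{1-k\rho_0}$. Since $\rho_0<\rho$, condition \eqref{eq_piece} holds. Let $(U,f)$ be given by Step 1.

As $0\le Q\le1$, we have $(1-Q)^2\le1-Q$. Together with $\rho_0s>1$, this yields
\begin{equation}\label{eq_gain}
\|e-b\|_0^2\le\eps^2-\|\Pi\chi e\|_0^2\le\eps^2-\frac{\eps^2}J+C\eps^{2\rho_0s}\le\Big(1-\frac1{2J}\Big)\eps^2 .
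\end{equation}
The operator $(1-\Delta)^{l/2}$ commutes with $\Pi$, and its commutator with $\chi$ has order $l-1$. Hence its commutator with $Q$ is bounded from $H^{l-1}$ to $L^2$, uniformly in $\eps$. By interpolation,
\begin{equation}\label{eq_commutator}
\|e-b\|_l\le\|e\|_l+C\|e\|_{l-1}\le\|e\|_l+C\eps^{1/l}(1+\|e\|_l).
\end{equation}
Similarly, $\|e-b\|_n\le C\|e\|_n\le C\eps^{1-n/s}\le C\eps^{1-\beta}$.

{\bf Step 3: the exact solution.}
Let $u$ solve $Pu=f$, $u(0)=e$. Put $z=u-U$ and $D=\|U\|_n+\|z\|_n$. The linear flow preserves each norm $\|\cdot\|_l$. Duhamel's formula, with the jumps included, and \eqref{eq_tame} give
\begin{equation}\label{eq_gronwall}
\|z(t)\|_l\le\|e-b\|_l+\eps^2+C\int_0^t\big(D^{m-1}\|z\|_l+D^{m-2}\|U\|_l\|z\|_n\big)~\rmd t'
\end{equation}
for $l\le s+2$, as long as $u$ exists. For $l=0$ the second term of the integrand can be omitted. At $t=t_1$ the right-hand side also bounds $\|u(t_1)\|_l$, because $U(t_1)$ is one of the errors in (P3).

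Taking $l=n$, a continuity argument shows that $\|z\|_n\le C\eps^{1-\beta}$ and $D\le2\eps^{\theta/2}$. In particular $u$ exists on $[0,t_1]$, and the second bound in \eqref{eq_low} holds. Taking $l=0$, we get
\begin{equation*}
\|u(t_1)\|_0\le(1+C\eps^\theta)\big(\|e-b\|_0+\eps^2\big).
\end{equation*}
With \eqref{eq_gain} this gives the third bound. For $l=s$ and $l=s+2$, \eqref{eq_uniform} implies $\|U\|_l\|z\|_n\le C\eps^{\theta/2-\beta}\le C$. Therefore
\begin{equation*}
\|u(t_1)\|_l\le(1+C\eps^\theta)\big(\|e-b\|_l+C\eps^{\theta/2}\big).
\end{equation*}
Since $\theta/2$ and $1/l$ are both larger than $1/(2s)$, this and \eqref{eq_commutator} prove \eqref{eq_high}.
\end{proof}

\subsection{Control algorithm and exact controllability}\label{se4.2}

Repeating this step on consecutive time intervals gives the following procedure.

\vspace{10pt}
\hrule\hrule
\vspace{6pt}
\noindent{\bf Algorithm 1: Null Control from an Arbitrary Open Set}
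\vspace{5pt}
\hrule
\vspace{6pt}
\noindent{\bf Input:} $u_0$, $s$ and the cutoffs $\chi_1,\dots,\chi_J$;\\
{\bf Output:} the concatenation of the controls $f_0,f_1,\dots$
\begin{enumerate}
\item[1:] Set $e_0:=u_0$;
\item[2:] {\bf For} $q=0,1,2,\dots$, as long as $e_q\ne0$
\item[3:] \quad Set $\eps:=\|e_q\|_0$ and select the cutoff $\chi$ that maximizes $\|\chi e_q\|_0$;
\item[4:] \quad Form the piece $b$ of $e_q$ by \eqref{eq_b};
\item[5:] \quad Take the control $f_q$ that removes $b$, as in \eqref{eq_uniform};
\item[6:] \quad Solve $Pu=f_q$, $u(0)=e_q$, and set $e_{q+1}:=u(\eps^\rho)$;
\item[7:] {\bf End}.
\end{enumerate}
\hrule\hrule
\vspace{10pt}

Its convergence yields our main result.

\begin{thm}\label{thm_main}
Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and let $\omega\subset M$ be open and nonempty. Let $m\ge3$ be odd, and let $c\in C^\infty(M;\mathbb R)$ have no zeros. There is $\beta\in(0,1)$, depending only on $(M,g)$, $\omega$ and $m$, with the following property.

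For every integer $s\ge n/\beta$ and every $T>0$ there is $\delta>0$ such that, whenever $\|u_0\|_{H^s}+\|u_1\|_{H^s}\le\delta$, problem \eqref{eq_main} has a solution $u\in C([0,T];H^n(M))$ with a control $f$ that is compactly supported in $(0,T)\times\omega$ and satisfies
\begin{equation}\label{eq_cost}
\|f\|_{C^{\lfloor\beta s\rfloor}([0,T]\times M)}\le\big(\|u_0\|_{L^2}+\|u_1\|_{L^2}\big)^\beta .
\end{equation}
If in addition $u_0,u_1\in C^\infty(M)$, then $f$ and $u$ can be chosen in $C^\infty([0,T]\times M)$.
\end{thm}

\begin{proof}
We first drive $u_0\ne0$ to zero.

{\bf Case 1: finite regularity.}
Run Algorithm 1. Take $\delta\le\eps_s$ so small that
\begin{equation*}
(1+\delta)\prod_{q\ge0}\Big(1+(\kappa_s^q\delta)^{\frac1{2s}}\Big)\le2 .
\end{equation*}
By induction, \eqref{eq_low} and \eqref{eq_high} give $\|e_q\|_0\le\kappa_s^q\|u_0\|_0$ and $\|e_q\|_s\le1$. So Lemma \ref{lem_onestep} applies at every step. The total duration $t_\infty$ and the total cost satisfy
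\begin{equation}\label{eq_total}
t_\infty\le C_s\|u_0\|_0^{1/s},\qquad \sum_q\|f_q\|_{C^{k_s}}\le C_s\|u_0\|_0^{\theta/2}.
\end{equation}
For small $\delta$ these are at most $T/8$ and $\frac14\|u_0\|_0^\beta$, respectively. Each $f_q$ has compact support in its own open time interval. Hence the concatenated control, extended by zero, is of class $C^{k_s}$ and has compact support in $(0,t_\infty]\times\overline{\omega'}$. By \eqref{eq_low}, $\|u(t)\|_n\to0$ as $t\to t_\infty$. Thus $u$, extended by zero, is a solution in $C([0,T/2];H^n)$.

{\bf Case 2: smooth data.}
Now all $e_q$ are smooth. By \eqref{eq_high} they are bounded in $H^{s+2}$. They tend to zero in $L^2$, and hence also in $H^{s+1}$. After finitely many steps, the state is therefore as small as Case 1 requires for the index $s+1$, and we restart the algorithm with that index. We continue in the same way with $s+2,s+3,\dots$, and stop if the state becomes zero.

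By \eqref{eq_total}, we can postpone the $j$th restart so long that the stage with index $s+j$ lasts at most $2^{-j}T/8$ and costs at most $2^{-j-2}\|u_0\|_0^\beta$ in $C^{k_{s+j}}$. Each stage consists of finitely many smooth controls, and $k_{s+j}\to\infty$. So the sum of all controls converges in every $C^k$. Its $C^{k_s}$ norm is at most $\frac12\|u_0\|_0^\beta$, and the total duration is at most $T/4$. As before, $u$ extends by zero to a solution in $C([0,T/2];H^n)$. It is smooth by persistence of regularity.

In either case, apply the same construction to $\overline{u_1}$, obtaining $(\tilde u,\tilde f)$ on $[0,T/2]$. On $[T/2,T]$ put $u(t)=\overline{\tilde u(T-t)}$ and $f(t)=\overline{\tilde f(T-t)}$. Both halves vanish near $t=T/2$. Together they solve \eqref{eq_main} and satisfy \eqref{eq_cost}.
\end{proof}

\subsection{The example of the sphere}\label{se4.3}

We finish by showing that Theorem \ref{thm_main} is a nonlinear effect. Let $M$ be the unit sphere in $\mathbb R^{n+1}$, and assume that $\overline\omega$ misses the great circle $x_1^2+x_2^2=1$. The classical $L^2$ normalized eigenfunctions $Y_l=C_l(x_1+\rmi x_2)^l$ have polynomially bounded constants $C_l$. Hence $\|Y_l\|_{L^2(\omega)}\le C\rme^{-\kappa l}$ for some $\kappa>0$. If $f$ drives $u_0$ to zero, then testing the equation against $\rme^{\rmi t\Delta}Y_l$ gives
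\begin{equation}\label{eq_sphere}
|\langle u_0,Y_l\rangle|\le C\rme^{-\kappa l}\|f\|_{L^1(0,T;L^2)}+\|N(u)\|_{L^1(0,T;L^2)} .
\end{equation}

If $c=0$, the last term is absent. Then no nonzero multiple of the smooth state $\sum_l\rme^{-\sqrt l}Y_l$ can be driven to zero, in any time, by any control in $L^1(0,T;L^2(\omega))$. If $c=\pm1$, Theorem \ref{thm_main} drives all sufficiently small multiples of this state to zero by smooth controls.

The same inequality limits the cost. Take $u_0=\eps Y_l$ with $\eps=\rme^{-\kappa l}$, which tends to zero in every $H^s$. Suppose that these states are driven to zero in time $T$ with $\|f\|_{C^n}\le C\eps^{\beta'}$, where $0<\beta'<1$. Then $\sup_t\|u\|_n\le C\eps^{\beta'}$, and \eqref{eq_sphere} gives $\eps\le C\eps^{1+\beta'}+C\eps^{m\beta'}$. Thus $\beta'\le1/m$. In particular, the H\"older estimate \eqref{eq_cost} cannot be replaced by a Lipschitz one.

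\begin{rem}
The exponent $\beta$ obtained above decreases with the number of levels used in Theorem \ref{thm_all}, and we do not claim that it is optimal. We also make no claim about large data. Smallness is used in Lemma \ref{lem_onestep} to control the action of the auxiliary waves on the rest of the state.
\end{rem}

\end{document}
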